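\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\tilde S}
\newcommand{\tY}{\tilde Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\He}{\mathrm{He}}

\title{Scan Statistics and the Optimal Gaussian Coupling of the Empirical Process and of Lattice Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We couple the uniform empirical process with a Brownian bridge so that, with probability tending to one, the independent sample approximates the bridge in the supremum norm as well as any configuration of $n$ points can. This determines the smallest possible error in the Koml\'os--Major--Tusn\'ady theorem. The error is a rounded CUSUM scan statistic. On the scale of counts it is $\frac14\log n$ plus a term with limiting distribution function $\exp\{-(e^2-1)e^{-4x}\}$. Corresponding results hold for the simple random walk, for binomial and Poisson walks, and for their bridges.
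\end{abstract}

\noindent\emph{AMS subject classifications.} Primary 60F17, 60G70; secondary 62G30, 62E20.

\noindent\emph{Keywords and phrases.} Strong approximation, optimal coupling, empirical process, scan statistics, Poisson approximation, Gumbel distribution.

\section{Introduction}

Let $X_1,\dots,X_n$ be independent, identically distributed random variables with partial sums $S_k$. Two statistics used to search such a sequence for a local signal are
\begin{equation}\label{scan1}
\max_{0\le i\le n-t}(S_{i+t}-S_i)
\end{equation}
and, for steps with negative mean, the CUSUM statistic
\begin{equation}\label{scan2}
\max_{0\le i<j\le n}(S_j-S_i).
\end{equation}
Fang and Siegmund (2016) proved Poisson approximations with rates of convergence for both. For more elaborate scans one often replaces the data by Gaussian noise and justifies this by a coupling; see, for example, Frick, Munk and Sieling (2014). The coupling is that of Koml\'os, Major and Tusn\'ady (1975, 1976). It keeps a random walk with an exponential moment within $O(\log n)$ of a Brownian motion. It also couples the empirical distribution function $F_n$ of $n$ independent uniform variables with a Brownian bridge $B^\circ$ so that
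\begin{equation}\label{En}
\mathcal E_n=\sup_{0\le u\le1}\big|nF_n(u)-nu-\sqrt n\,B^\circ(u)\big|
\end{equation}
is $O(\log n)$. This paper determines how small these errors can be made.

The order $\log n$ cannot be improved, by B\'artfai (1966) and by the law of Erd\H os and R\'enyi (1970) for \eqref{scan1}. Bretagnolle and Massart (1989) obtained the explicit bound $\P(\mathcal E_n>12\log n+x)\le2e^{-x/6}$. Chatterjee (2012) gave a proof for the simple random walk by Stein's method, Dimitrov and Wu (2021) treated bridges, and Ye and Austern (2025) derived computable bounds with applications to change-point detection. The work closest to ours is Section 6.3 of Huang, Lin, Wang and Pang (2026). Because $F_n$ is nondecreasing, $\mathcal E_n$ is at least half the largest drop of $nu+\sqrt nB^\circ(u)$, a statistic of the form \eqref{scan2}. They deduce that $\mathcal E_n\ge(\frac14-o(1))\log n$ under every coupling. They also distinguish the best approximation by $n$ freely chosen points from the best approximation by an independent sample, and they note that they do not construct a sample attaining $\frac14$.

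We show that, in the supremum norm, these two best approximations have \emph{exactly the same error} with probability tending to one. The Poisson approximation for \eqref{scan2} then gives the limit law of that error.

Section 2 contains the results and Section 3 the proofs. Section 4 describes what remains open.

\section{Main results}

\subsection{The empirical process}

Let $\mathcal R_n(B^\circ)$ be the infimum of the right-hand side of \eqref{En} over all configurations of $n$ points in $[0,1]$, chosen with knowledge of $B^\circ$. Every coupling has $\mathcal E_n\ge\mathcal R_n(B^\circ)$.

\begin{theorem}\label{t1}
There is $c>0$ such that, for all large $n$, an independent uniform sample of size $n$ and a Brownian bridge can be coupled so that
\[
\P\{\mathcal E_n=\mathcal R_n(B^\circ)\}\ge1-n^{-c}.
\]
Under this coupling, for every real $x$,
\begin{equation}\label{gumbel}
\lim_{n\to\infty}\P\big(\mathcal E_n\le\tfrac14\log n+x\big)=\exp\{-(e^2-1)e^{-4x}\}.
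\end{equation}
Under any sequence of couplings, the upper limit of the probability in \eqref{gumbel} is at most the right-hand side.
\end{theorem}

\subsection{Lattice random walks and their bridges}

Let $X$ be a nonnegative integer-valued random variable with span $1$, with $\P(X=0)>0$, and with all exponential moments. Let $\mu$ and $\sigma^2$ be its mean and variance, and let $x^*\le\infty$ be its largest value. Replacing $X$ by $x^*-X$ if necessary, we assume $\mu\le x^*/2$. Let $S$ be the walk with steps distributed as $X$, and let $Y$ be a Brownian motion with drift $\mu$ and variance $\sigma^2$. We consider two cases.
\begin{itemize}
\item[] Case 1: $S$ and $Y$ are unconditioned.
\item[] Case 2: both are conditioned to equal $s_n$ at time $n$, where $s_n=n\mu+O(\sqrt n)$ is an integer.
\end{itemize}
Time runs over $\mathbb T=\{0,\dots,n\}$. When $X$ is Poisson we also allow $\mathbb T=[0,n]$, with $S$ a Poisson process. A path on $\mathbb T$ is \emph{admissible} if it is integer-valued and nondecreasing, with steps at most $x^*$. Put
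\[
R(Y)=\inf_{f\text{ admissible}}\ \sup_{t\in\mathbb T}|f(t)-Y_t|.
\]

Let $I$ be the Cram\'er rate function of $(X-\mu)/\sigma$, let $\kappa$ be the third moment of this variable, and let $m=\mu/\sigma$. Define $x(z)$ to be the largest solution of $I(x)\le z^2/2$ if $z\ge0$, and the smallest if $z\le0$. Set
\[
v(z)=x(z)-z,\qquad \omega(z)=v(z)/z^2,\qquad\omega(0)=\kappa/6,\qquad\gamma=\max_z|\omega(z)|.
\]
The function $\omega$ is continuous, is smooth near $0$, and vanishes at infinity. Our condition is
\begin{itemize}
\item[(E)] $|\omega|$ attains its maximum only at points where $I(x(z))<z^2/2$.
\end{itemize}
At such points $x(z)$ is an endpoint of the support. Maximizing $(|z|-m)/z^2$ shows that, under (E),
\[
\gamma=1/(4m).
\]
The maximizer is $z=-2m$, together with $z=2m$ when $x^*=2\mu$.

\begin{theorem}\label{t2}
Assume \textup{(E)}. There is $c>0$ such that, in both cases and for all large $n$, some coupling satisfies
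\[
\P\Big(\sup_{t\in\mathbb T}|S_t-Y_t|=R(Y)\Big)\ge1-n^{-c}.
\]
\end{theorem}

\begin{theorem}\label{t3}
Assume \textup{(E)}. In both cases, for every real $x$,
\[
\lim_{n\to\infty}\P\Big(R(Y)\le\frac{\sigma^2}{4\mu}(\log n+x)\Big)=\exp(-\lambda e^{-x}),
\qquad \lambda=k\,\mu\,(e^{2\mu/\sigma^2}-1)\,\nu^2 .
\]
Here $k=2$ if $x^*=2\mu$ and $k=1$ otherwise. In continuous time $\nu=1$. In discrete time, with $\Phi$ the standard normal distribution function,
\[
\nu=\frac{\sigma^2}{2\mu^2}\exp\Big\{-2\sum_{j\ge1}j^{-1}\Phi(-m\sqrt j)\Big\}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{t2} says that one coupling is optimal at all thresholds at once. Uniformly in $r$, the largest value of $\P(\sup|S-Y|\le r)$ over all couplings is $\P(R(Y)\le r)+O(n^{-c})$.
\end{remark}

\begin{remark}\label{r2}
The function $\omega$ compares fixed-window scans. Take $t=2z^{-2}\log n$ in \eqref{scan1}, using minima if $z<0$. By the Erd\H os--R\'enyi law, the statistics of $S$ and $Y$ differ by $(2\sigma|\omega(z)|+o(1))\log n$. Condition (E) says that the worst comparison occurs where $Y$ moves faster than $S$ is able to.
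\end{remark}

\begin{example}\label{ex1}
Let $X$ be Poisson with mean $1$, so that $I(x)=(1+x)\log(1+x)-x$. For $z\ge0$, Bernstein's inequality gives $0\le\omega\le1/6$. For $z<0$ we have $\omega\ge0$. If $z=-2u$ with $0<u<1$, the bound $\log(1-u)\le-u-u^2/2$ gives
\[
I(z+z^2/4)\le2u^2-u^4<z^2/2,
\]
so $\omega(z)<1/4$. For $z\le-2$ we have $\omega=(|z|-1)/z^2$. Since $I(-1)=1<2$, (E) holds. A Poisson process conditioned on $S_n=n$ is $nF_n(t/n)$, so Theorem \ref{t1} is a special case of Theorems \ref{t2} and \ref{t3}.
\end{example}

\begin{example}
Let $X$ be Bernoulli with $p\le1/2$, and let $q=1-p$. The rate function of $X$ has second derivative $1/\{y(1-y)\}$. This lies between $1/(pq)$ and $1/(qy)$ for $y\le p$, and between $1/(qy)$ and $1/\{p(1-y)\}$ for $y\ge p$. Comparison with Example \ref{ex1} gives
\[
0\le\sigma\omega\le q/4\quad(z<0),\qquad -p/4\le\sigma\omega\le q/6\quad(z\ge0).
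\]
The values $q/4$ and $-p/4$ are taken only at $z=-2p/\sigma$ and $z=2q/\sigma$. As $\log(1/q)<2p/q$, (E) holds. Convolution powers only rescale $\omega$ and its argument, so (E) holds for all binomial and Poisson laws.

In particular, the optimal error in coupling a simple $\pm1$ random walk with a standard Brownian motion at times $0,\dots,n$ is $\frac14\log n$ plus a term with limiting distribution function $\exp\{-(e^4-1)\nu^2e^{-4x}\}$. Here $\nu\approx0.32$.
\end{example}

\section{Proofs}

Throughout, $n$ is large and $a=\log n$. Put $\tS_t=(S_t-\mu t)/\sigma$ and $\tY_t=(Y_t-\mu t)/\sigma$. Between integers, $S$ is extended in any nondecreasing way. Constants $C_0,c_0$ depend only on the law of $X$. Constants $C,c$ may also depend on parameters that have already been fixed.

We use four standard facts.

First, by Strassen (1965), laws $P$ and $Q$ have a coupling that gives mass at least $1-\epsilon$ to a closed set of pairs if $P(A)+Q(A')\le1+\epsilon$ for all closed $A,A'$ whose product misses that set.

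Second, uniformly over lattice points $Lx$ with $x$ in a compact subset of the interior of $\{I<\infty\}$,
\begin{equation}\label{saddle}
\P(\tS_L=Lx)=\sigma^{-1}\{I''(x)/(2\pi L)\}^{1/2}e^{-LI(x)}\{1+O(1/L)\};
\end{equation}
see Daniels (1954) or Jensen (1995, Chapter 2).

Third, let $Z$ be a standard Gaussian vector and $Q(A)=Z^{\top}AZ-\operatorname{tr}A$. If $A$ is symmetric with eigenvalues $\lambda_i$, then for $2|\theta|\,\|A\|<1$ and $p\ge2$,
\begin{equation}\label{quad}
\begin{gathered}
\log\E e^{\theta Q(A)}=-\sum_i\{\theta\lambda_i+\tfrac12\log(1-2\theta\lambda_i)\},\\
\|Q(A)\|_p\le C_0(\sqrt p\,\|A\|_{\HS}+p\|A\|).
\end{gathered}
\end{equation}

Fourth, suppose the $i$th factor of a product measure is given a density that differs from $1$ by at most $p_i+g_i$, where $0\le g_i\le\epsilon$ and $\int g_i\le p_i$. By the chi-square bound on relative entropy and Pinsker's inequality, the product moves in total variation by at most
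\begin{equation}\label{tv}
\Big\{\sum_i(p_i^2+p_i\epsilon)\Big\}^{1/2}.
\end{equation}

Our main tool is a coupling whose large errors have a known shape. A \emph{grid} divides $[0,n]$ into $N$ \emph{cells} of length $\ell=n/N$, grouped into \emph{blocks} of $d$ cells. For the walk, grid points are rounded to integers. For a standard Brownian motion $B$, let $Z_i$ be its increment over cell $i$ divided by $\sqrt\ell$. The \emph{cost} of a set of cells is $\frac12\sum Z_i^2$.

Let $k_i$ be the following piecewise linear function. In the block containing cell $i$, it equals $-\frac12$ to the left of that cell and $\frac12$ to the right. Across each of the two neighbouring blocks it returns linearly to zero. For a function $g$ put
\[
g_\ell(z)=\ell g(z/\sqrt\ell),\qquad H^g=\sum_{i=1}^Ng_\ell(Z_i)k_i .
\]

\begin{proposition}\label{p1}
Let $\psi$ be smooth, with compact support not containing $0$, and with $|\psi(z)|\le\gamma z^2$. Put $\gamma_\psi=\sup|v(z)-\psi(z)|/z^2$. For every sufficiently small $\eta>0$ there are $c>0$ and grids with
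\[
ca\le\ell\le\eta a,\qquad a/\eta^2\le d\ell\le a/c,
\]
such that the following holds. Condition on $\tS_n=s$, where $|s|\le c\sqrt{na}$. There are a coupling with $B$ and an event $\Omega$, with $\P(\Omega^c)\le n^{-c}$, on which $\Delta_t=(\tS_t-ts/n)-(B_t-tB_n/n)$ satisfies
\begin{equation}\label{p1a}
\sup_{0\le t\le n}|\Delta_t-H^\psi(t)|\le(\gamma_\psi+\eta)a .
\end{equation}
Moreover, for every $t$,
\begin{equation}\label{p1b}
\P(|\Delta_t|>\gamma a/2,\ \Omega)\le n^{-c_0}.
\end{equation}
\end{proposition}

The proposition does not require (E). It is proved in Sections \ref{s33} and \ref{s34}. Write $c_1\le1$ for its constant $c$ when $\psi=0$ and $\eta\le1$ is fixed.

\subsection{Proof of Theorem \ref{t2}}

Define
\[
R_-(Y)=\sup_{s\le t}\ \min_{j\in\mathbb Z}\max(Y_s-j,\ j-Y_t).
\]
Let $R^*=R_-(Y)$, except that when $x^*=2\mu$ we take the larger of $R_-(Y)$ and $R_-(x^*t-Y_t)$. Taking $j=f(s)$ for an admissible $f$ shows that $R^*\le R$.

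We first erase from the Gaussian path the few places where the error is nearly $\gamma a$. We then put such places back at fresh locations, each with a piece of walk fitted to it. That piece is constructed in Lemma \ref{l1}, after the proof.

\begin{proof}[Proof of Theorem \ref{t2}]
Choose small positive numbers $\rho,\vartheta,\beta,\delta$ in this order, each much smaller than its predecessor. Let $\mathcal Z$ be the set of points within $\rho^3$ of a maximizer of $|\omega|$. By (E), $x(z)=\pm m$ on $\mathcal Z$, so $v$ is smooth there and has the sign opposite to $z$.

Let $\psi$ be $\vartheta v$ times a smooth cutoff that is supported in the interior of $\mathcal Z$ and equals $1$ near the maximizers. Then
\[
|\psi(z)|\le\vartheta\gamma z^2,\qquad\gamma_\psi\le(1-\vartheta)\gamma,\qquad z^2-(z+\psi(z))^2\ge m|\psi(z)|.
\]
Put $\eta=\vartheta\gamma\delta/3$. In Case 1, use \eqref{saddle} to couple $\tS_n$ and $\tY_n$ within $1/\sigma$, except with probability $n^{-c}$. In both cases apply Proposition \ref{p1} given $\tS_n$, and let $\tY$ have the same bridge as $B$.

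Divide $[0,n]$ into \emph{windows} with integer endpoints and lengths in $[n^\beta,2n^\beta]$. The \emph{core} of a window consists of its blocks at distance at least $n^{\beta/2}$ from its ends. Let $\hat Z_i$ be $Z_i$ minus the average over the core. Call a triple $\cT$ of consecutive blocks of the core \emph{critical} if
\[
\tfrac12\sum_{i\in\cT}|\psi_\ell(\hat Z_i)|\ge\vartheta\gamma(1-\delta)a .
\]
This forces $\frac12\sum_{\cT}\hat Z_i^2\ge(1-\delta)a$, which has probability at most $n^{-1+\delta+o(1)}$. A window is critical if it contains a critical triple. This depends only on the bridge of $B$ over the window. Let $q$ be the law of that bridge, and let $p$ be the probability that it is critical. The sum of $p$ over all windows is at most $n^{\delta+o(1)}$.

\emph{Step 1: erasing.} In each critical window take the first critical triple $\cT$, and add to $\tY$ the function
\[
g=\sum_{i\in\cT}\lfloor\psi_\ell(\hat Z_i)\rfloor k_i .
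\]
If $\sum\hat Z_i^2>4a$ over the five blocks supporting $g$, resample the bridge from $q$ instead.

By union bounds, the following hold with probability at least $1-n^{-c}$.
\begin{itemize}
\item Any five consecutive blocks have cost at most $(1+\delta)a$.
\item Every triple of cost at least $(1-2\delta)a$ lies in a core, and no window contains two disjoint triples of this kind.
\item $|Z_i-\hat Z_i|\le n^{-\beta/3}$ for all $i$.
\end{itemize}
The value $H^\psi(t)$ involves only the triple centred at the block of $t$. If that triple meets a chosen $\cT$, its cells outside $\cT$ have cost at most $3\delta a$. Otherwise it is not critical, or it leaves the cores and has cost below $(1-2\delta)a$. Hence $|H^\psi-\sum g|\le\vartheta\gamma(1-\delta)a+O(1)$. By \eqref{p1a}, the modified path satisfies
\begin{equation}\label{erased}
\sup_t|\tS_t-\tY_t|\le(\gamma-\eta)a .
\end{equation}

The modified bridge has law $q|_{\text{not critical}}+\nu_0$, where $\nu_0$ has mass $p$. Adding $g$ changes $\hat Z_i$ by $\psi_\ell(\hat Z_i)/\sqrt\ell$ for $i\in\cT$. The sloping parts of the $k_i$ and the rounding add a further vector of norm at most $C_0a/\sqrt{d\ell}\le C_0\eta\sqrt a$. So the cost falls by at least
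\[
m\vartheta\gamma(1-\delta)a-C_0\eta a\ge\vartheta a/5 .
\]
There are at most $n^{\beta+o(1)}$ possible functions $g$. Applying the Cameron--Martin formula to each gives $d\nu_0/dq\le n^{-\vartheta/6}$.

\emph{Step 2: planting.} Select each window with its probability $p$, independently of everything else. In a selected window keep the endpoint values of both paths, and replace the two bridges by a fresh pair from Lemma \ref{l1}. The Gaussian bridge now has law
\[
q-p\,q|_{\text{not critical}}+(1-p)\nu_0 .
\]
Given its values at the ends of the windows, each process has independent bridges. By \eqref{tv} and Lemma \ref{l1}(b), both processes have their correct laws up to total variation $n^{-c}$.

It remains to remove the errors inherited from the ends of a selected window. Add to its Gaussian bridge the linear interpolation of these two errors, brought linearly to zero within distance $n^{\beta/4}$ of the ends. On the event \eqref{erased}, this function has Cameron--Martin norm at most $Can^{-\beta/8}$. It is linear on the core, so it shifts only a Gaussian component that is independent of the event that the window is critical. The total change in law is at most $n^{\delta-\beta/8+o(1)}+n^{-c}$.

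The selection is independent of the paths, and $\delta$ is small compared with $c_0$ and $c_1^2\beta$. By \eqref{p1b}, \eqref{saddle} and Lemma \ref{l1}(c), with probability $1-n^{-c}$ every selected window has end errors at most $\gamma a/2+O(1)$ and avoids the exceptional event of the lemma. Then \eqref{erased} and Lemma \ref{l1}(d) give
\[
\sup_{t\in\mathbb T}|S_t-Y_t|\le\max\{\sigma(\gamma-\eta)a,\ R^*\}.
\]
Changing each process on an event of probability $n^{-c}$ makes the marginal laws exact.

Finally, over an interval of length $\lceil a/(2m^2)\rceil$, the process $B_t+mt$ falls by more than $(2\gamma-\eta)a$ with probability at least $n^{-1+c}$. There are $n^{1-o(1)}$ disjoint such intervals, and passing to a bridge changes the falls by $o(1)$. So $R^*>\sigma(\gamma-\eta)a$ with probability $1-n^{-c}$. Hence, with probability $1-n^{-c}$,
\begin{equation}\label{allequal}
\sup_{t\in\mathbb T}|S_t-Y_t|=R=R^*. \qedhere
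\end{equation}
\end{proof}

\begin{lemma}\label{l1}
Translate a window to $[0,L]$, and let $s$ be a possible value of $\tS_L$. There are a bridge $B^*$, a walk path $S^*$ from $0$ to $s$, and an exceptional event $\mathcal X$, with the following properties.
\begin{itemize}
\item[(a)] $B^*$ has law $q(\,\cdot\mid\text{critical})$.
\item[(b)] $p\,\P(S^*\in\cdot)\le n^{-c_2}\,\P(\tS\in\cdot\mid\tS_L=s)$, where $c_2>0$ depends only on the law of $X$.
\item[(c)] If $|s|\le\frac14c_1\sqrt{L\log L}$, then $p\,\P(\mathcal X)\le Ln^{-1-\delta}$.
\item[(d)] Off $\mathcal X$, the error $|S^*_t-ts/L-B^*_t|$ is at most $\gamma a/4$ within $n^{\beta/4}$ of the ends. At the other times in $\mathbb T$ it is at most $\max\{(\gamma-\eta)a,R^*/\sigma\}$, where $R^*$ is computed from $\mu t+\sigma(ts/L+B^*_t)$ on $[n^{\beta/4},L-n^{\beta/4}]$.
\end{itemize}
\end{lemma}

\begin{proof}
Draw $B^*$ as in (a), and let $\cT$ be its first critical triple. The \emph{segment} is $\cT$ together with one block on each side. Let $\zeta_i$ be the mean slope of $B^*$ over cell $i$. Let $A_\pm$ be the set of cells of $\cT$ with $\zeta_i\in\mathcal Z$ and $\pm\zeta_i>0$.

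Let $\mathcal A_\cT$ be the event that the segment has cost at most $(1+2\delta)a$, that $A_-\cup A_+$ has cost at least $(1-2\delta)a$, and that $B^*$ varies by at most $\rho^3a$ over each cell of the segment. For a fixed $\cT$, under $q$,
\begin{equation}\label{AT}
\P(\mathcal A_\cT)\le n^{-1+3\delta},\qquad\P(\cT\text{ is critical},\ \mathcal A_\cT^c)\le n^{-1-2\delta+o(1)}.
\end{equation}
We construct $S^*$ on $\mathcal A_\cT$. If $s$ is outside the range in (c), or if any part of the construction fails, we declare $\mathcal X$ and let $S^*$ be an independent walk bridge.

\emph{The segment.} Measure time and height in units of $a$, and write $|\cdot|$ for length. The cost bounds give
\[
m(|A_-|+|A_+|)=2\gamma+O(\rho^3).
\]
Assume $|A_-|\ge|A_+|$. The other case occurs only if $x^*=2\mu$, and is its mirror image.

We shall choose a set $A'$ of cells outside $A_-$ with $|A'|\le12\rho$. On $A_-\cup A'$ every step of $S^*$ is minimal. On $A_+\setminus A'$ every step is maximal. On each remaining cell we prescribe a sum $\ell x(\zeta_i)+o(\ell)$ that has probability at least $\exp\{-\ell\zeta_i^2/2-o(\ell)\}$, which is possible by \eqref{saddle}. We fill in that cell with a walk bridge. The height of $S^*$ on the segment is still free to be shifted by lattice steps.

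Let $e$ be the error $S^*_t-ts/L-B_t^*$ in these units. The cells outside $A_-\cup A_+$ have total cost at most $4\delta a$, and $|v(z)|\le\gamma z^2$. We distinguish three cases.

(i) Suppose $|A_+|\ge\rho^2$. Take $A'=\emptyset$. Up to a uniform error $O(\rho^3)$, the function $e$ has slope $m$ on $A_-$, slope $-m$ on $A_+$, and slope $0$ elsewhere. Its oscillation is at most $2\gamma-m\rho^2+O(\rho^3)$.

In the other two cases $|A_+|<\rho^2$. Up to a uniform error $O(\rho^2)$, the function $e$ then has slope $m$ on $A_-$, slope $-m$ on $A'$, and slope $0$ elsewhere. Choose grid points $t_1<t_2$ so that length $\rho+O(\eta)$ of $A_-$ lies on each side of $[t_1,t_2]$.

(ii) Suppose $|[t_1,t_2]\setminus A_-|\ge\rho$. Let $A'$ be a part of this set of length $\rho+O(\eta)$. Every interval either contains $A'$ or misses one of the two end pieces of $A_-$. So the oscillation of $e$ is at most $2\gamma-m\rho+O(\rho^2)$.

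In (i) and (ii), centring gives $|e|\le\gamma-\rho^3$ on the segment.

(iii) Otherwise let $J=[t_1-5\rho,t_2+5\rho]$, rounded to cells, and let $A'=J\setminus A_-$. On $J$ we have $e(t)=e(t_1)+m(t-t_1)+O(\rho)$, so the minimum of $e$ on $J$ precedes its maximum. In the original units the walk is constant on $J$, and the Gaussian path takes its maximum over $J$ before its minimum. Choose the integer level that minimizes the error on $J$. By the definition of $R_-$, that error is at most $R^*$.

Up to $O(\rho^2)$, we have $e-e(t_1)\in[3m\rho,5m\rho]$ to the left of $J$, and $e(t_2)-e\in[3m\rho,5m\rho]$ to the right. The oscillation of $e$ on $J$ is at most $2\gamma+O(\rho^2)$. Therefore $|e|\le\gamma-m\rho$ on the rest of the segment.

In every case $|e|\le\gamma-\rho^3$ at both ends of the segment. Let $I_*$ be the largest value of $I(x(z))$ at a maximizer $z$ of $|\omega|$. By (E), $3c_2:=1-I_*/(2m^2)$ is positive. The prescribed cell sums have joint probability at least
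\begin{equation}\label{cheap}
\exp[-a\{I_*/(2m^2)+O(\rho)\}]\ge n^{-1+2c_2}.
\end{equation}

\emph{The two sides.} On each side of the segment the endpoints of $S^*$ are now fixed. Draw $S^*$ there from its conditional law given the Gaussian bridge, under the coupling of Proposition \ref{p1} with $\psi=0$. When that coupling succeeds, the error is within $(\gamma+1)\log L$ of the linear interpolation between $0$ and the error at the end of the segment. This proves (d).

For (b) and (c), note that $p$ times the law of $B^*$ is dominated by $q$. So it suffices to run the construction under $q$ for each fixed $\cT$, and to sum over $\cT$. Under $q$, given the path on the segment, the two sides are independent Brownian bridges. Each has length $u\ge n^{\beta/2}/2$.

Given the increments on the segment, the probability that the walk increment required on a side exceeds $c_1\sqrt{u\log u}$, or that the coupling on that side fails, is at most $n^{-c_0\beta}$. With \eqref{AT} this gives (c).

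Given its values at the grid points of the segment, $S^*$ has the same conditional law as the true walk. By \eqref{saddle} and \eqref{cheap}, the true walk takes any such values with probability at least $n^{-4\beta-1+2c_2}$. So the density in (b) is at most $L\,n^{-1+3\delta}n^{4\beta+1-2c_2}+p\le n^{-c_2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

By \eqref{allequal} it suffices to treat $R^*$. Put $\theta=2\mu/\sigma^2$ and $r=(a+x)/(2\theta)$. We have $R_-(Y)>r$ exactly when there are $s\le t$ such that $[Y_s-r,Y_t+r]$ contains no integer. Call such a pair a \emph{violation}. It requires a drop $Y_s-Y_t>2r-1$, which we call \emph{large}.

Consider Case 1. Divide $[0,n]$ into about $\sqrt n$ stretches of length $T\sim\sqrt n$. Put gaps of length about $n^{1/4}$ between them and at both ends. Let $D$ be the largest drop in a stretch. Uniformly for $b=2r+O(1)$,
\begin{equation}\label{cusum}
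\P(D\ge b)=(1+o(1))\,T\theta\mu\nu^2e^{-\theta b}.
\end{equation}
In discrete time this is Theorem 2.2 of Fang and Siegmund (2016) for $N(-\mu,\sigma^2)$ steps. In continuous time it follows because the running maximum at the first drop of size $b$ is exponential with mean $(e^{\theta b}-1)/\theta$ (Taylor, 1975).

With probability tending to one, every large drop lasts at most $a^2$ and avoids the gaps. By the strong Markov property and \eqref{cusum}, we may also assume that no stretch contains two large drops on disjoint intervals.

Suppose $(s,t)$ is a violation, and let $(s^*,t^*)$ realize $D$ in the same stretch. The two intervals meet, so $Y_s\le Y_{s^*}$ and $Y_t\ge Y_{t^*}$. Hence $(s^*,t^*)$ is also a violation.

Condition on the increments within all the stretches. Because of the gaps, the values of $Y$ modulo $1$ at the starts of the stretches are independent and uniform, up to total variation $o(1)$. An interval of length $2r-D$ with uniform phase misses $\mathbb Z$ with probability $\P(D+U>2r\mid D)$, where $U$ is uniform on $[0,1]$. By \eqref{cusum},
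\[
\P(D+U>2r)=(1+o(1))\,(T/n)\,\mu\nu^2(e^\theta-1)e^{-x}.
\]
Independence of the stretches gives the result when $k=1$.

When $k=2$, a large drop of $Y$ is a decreasing event and a large drop of $x^*t-Y_t$ is an increasing event. By Harris's inequality, both occur in a given stretch with probability $O(1/n)$. So the two intensities add.

In Case 2, use the bridge $Y_t-t(Y_n-s_n)/n$. Its large drops differ from those of $Y$ by $o(1)$. The statement about phases remains true when we also condition on $Y_n$. The limit is therefore the same. \qed

\subsection{Proof of Proposition \ref{p1}}\label{s33}

We begin with a hierarchical coupling in the manner of Koml\'os, Major and Tusn\'ady, and identify its error as an explicit function $G$ of the Gaussian variables. When $\kappa\ne0$, every scale contributes to $G$. We then reduce $G$ by moving the Gaussian variables along a flow that almost preserves their law. Such flows on Gaussian space go back to Cruzeiro (1983).

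A \emph{field} is a sequence $V(t)$ of smooth functions of $Z$, indexed by grid points, which we now number by integers. Put
\[
V_i'=V(i)-V(i-1),\qquad\D_i=Z_i-\partial_i,\qquad\D V=\sum_{i=1}^N\D_iV_i',\qquad\|V\|=\max_{0\le t\le N}|V(t)|.
\]
Write $\Xi\preceq y$ if $\E(\Xi-y)^+=O(1/n)$. We obtain such bounds from $L^p$ norms with $p=a$. In that norm a maximum of $n^C$ variables costs only a constant factor.

\begin{proof}[Proof of Proposition \ref{p1}]
It suffices to prove \eqref{p1a} with $C_0\eta$ in place of $\eta$. Conditioning on $\tS_n=s$ multiplies probabilities by at most $n$.

Choose $\tau\le\eta$ so small that, with probability $1-O(1/n)$, none of $\tS,B,H^\psi$ varies by more than $\eta a$ over a cell of length at most $\tau a$. This is possible by Chernoff's bound, and it lets us work at grid points. Choose an integer $K\ge2$ with $\sigma\log K\ge1/\eta$. Next choose a smooth $h$, with compact support not containing $0$, such that $v_0(z)=\kappa z^2/6+h(z)$ satisfies
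\begin{equation}\label{v0}
|v_0-v|\le\eta z^2\ \text{ for }|z|\le5\sqrt{K/\tau},\qquad|v_0-\psi|\le(\gamma_\psi+\eta)z^2\ \text{ everywhere}.
\end{equation}
This is possible because $\omega$ is continuous and $|\kappa|/6\le\gamma_\psi$. Finally take $d$ large. Let $N/d$ be the power of $K$ for which $\tau a/K<\ell\le\tau a$. In this subsection, constants $C$ do not depend on $d$.

Arrange the blocks as the leaves of a $K$-ary tree of intervals, called \emph{nodes}. The children of a block are its cells. For a node $\mathcal I$, let $z_{\mathcal I}$ be the vector of standardized increments of $B$ over its children. For a vector $z$ of length $k$ with mean $\bar z$, put
\[
\Pi z=z-\bar z,\qquad F(z)=\Pi\big((z_i^2)_i\big)+\bar z\,\Pi z .
\]
With $\He(z)=z^3-3z$, direct calculation gives
\begin{equation}\label{divF}
z\cdot F(z)-\operatorname{div}F(z)=\sum_i\He(z_i)-k^{-1/2}\He(\sqrt k\,\bar z).
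\end{equation}

To each node attach the function that vanishes outside it, is linear on its children, and has increments $\frac\kappa6F(z_{\mathcal I})$ over them. Let $G_1$ be the sum of these functions. Let $G_2$ be the field that vanishes at the ends of blocks and has increments $\Pi h_\ell(z_{\mathcal I})$ on each block. Put $G=G_1+G_2$. The identity \eqref{divF} telescopes to
\begin{equation}\label{divG}
\D G_1=\frac\kappa6\Big\{\sum_i\He(Z_i)-N^{-1/2}\He\Big(N^{-1/2}\sum_iZ_i\Big)\Big\}.
\end{equation}
If the vectors $z_{\mathcal I}$ are changed to $z^*_{\mathcal I}$, then $G$ and $H^\psi$ change by at most
\begin{equation}\label{lip}
C\sum_{\text{levels}}\ \max_{\mathcal I}\,(|z_{\mathcal I}|+|z^*_{\mathcal I}|)\,|z_{\mathcal I}-z^*_{\mathcal I}| .
\end{equation}
Also $|G(t)|\le C\sum_{\mathcal I\ni t}|z_{\mathcal I}|^2$. This quadratic form has bounded norm and trace $O(a)$, so $\|G\|+\|H^\psi\|\preceq Ca$.

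Lemma \ref{l2} gives a coupling under which, with probability $1-n^{-c}$,
\begin{equation}\label{base}
\|\Delta-G\|\le C_0\eta a .
\end{equation}
Lemma \ref{l5} gives a field $U$, depending only on $Z_1,\dots,Z_N$, such that
\begin{gather}
\E|\D U|\le n^{-c},\qquad\|G-U-H^\psi\|\preceq(\gamma_\psi+C_0\eta)a,\label{U1}\\
\E\Big(\max_{\text{blocks }\mathcal I}\Big(\sum_{i\in\mathcal I}U_i'^2\Big)^{1/2}-Ca/\sqrt d\Big)^+\le n^{-c},\label{U2}\\
\E\big(|(G-U)(t)|-C_0xa\big)^+\le n^{-c(x)}\qquad(x\ge\eta,\ 0\le t\le N).\label{U3}
\end{gather}
Here $c(x)>0$ depends only on $x$ and the law of $X$.

Solve $dZ^u/du=U'(Z^u)/\sqrt\ell$ for $0\le u\le1$, starting from $Z^0=Z$. Along trajectories, the logarithm of the density relative to Gaussian measure has derivative $\D U/\sqrt\ell$. Kill trajectories at rate $(\D U)^+/\sqrt\ell$. Then at every time the surviving law is dominated by Gaussian measure.

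This domination has three consequences. There is no explosion before killing, since $\E|U'|<\infty$. The probability of killing is at most $n^{-c}$. By Jensen's inequality, the bounds above hold for time averages along surviving trajectories. On the killing event we redraw $Z^1$ from the missing mass, so that $Z^1$ is exactly standard Gaussian.

With probability $1-n^{-c}$, the path moves by at most $Ca$ during the flow. By \eqref{U2}, the vector of each block moves by at most $Ca/\sqrt{d\ell}$. So, by \eqref{lip}, $G$ and $H^\psi$ vary along the flow by at most $Ca/\sqrt d\le\eta a$. Since $G(0)=G(N)=0$, the bound \eqref{U3} with $x=\eta$ controls the motion of the two endpoints.

Let $B$ now be a Brownian motion built from $Z^1$. On an event $\Omega$ of probability $1-n^{-c}$,
\[
\Big\|\Delta-\int_0^1(G-U)(Z^u)\,du\Big\|\le C_0\eta a .
\]
Now \eqref{p1a} follows from \eqref{U1}. The bound \eqref{p1b} follows from \eqref{U3} with $x$ a small fixed multiple of $\gamma$.
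\end{proof}

\begin{lemma}\label{l2}
If $d$ is large and $c$ is small, some coupling satisfies \eqref{base}.
\end{lemma}

\begin{proof}
Draw $B_n$ independently of the walk, and go down the tree. At each node, given the walk's sum over it, couple the sums over the children with $\Pi z_{\mathcal I}$. Use Lemma \ref{l4} at blocks and Lemma \ref{l3} at the other nodes. If the standardized sum exceeds $3\sqrt a$ in absolute value, use an independent coupling. Each $\Pi z_{\mathcal I}$ is standard Gaussian given the past, so $Z$ is standard Gaussian.

With probability $1-O(1/n)$, all sums are in range, all couplings succeed, and all $|z_{\mathcal I}|\le3\sqrt a$. There are at most $a/\log K$ levels. So the errors in the two lemmas and in \eqref{v0} add up to at most $C_0\eta a+Ca/\sqrt d$.

Up to these errors, $\Delta$ is $G$ evaluated at vectors $z^*_{\mathcal I}$ that differ from $z_{\mathcal I}$ only in their means. For a node of length $L$,
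\[
|z_{\mathcal I}-z_{\mathcal I}^*|\le C(\|\Delta\|+a)/\sqrt L+\sqrt L\,|s-B_n|/n .
\]
By \eqref{lip},
\[
\|\Delta-G\|\le C_0\eta a+C(\|\Delta\|+a)/\sqrt d+C|s-B_n|\sqrt{a/n}.
\]
Since $\|G\|\preceq Ca$, the lemma follows.
\end{proof}

\begin{lemma}\label{l3}
Let $L\le n$, with $L/a$ sufficiently large. Let $\sqrt L\,u_1,\dots,\sqrt L\,u_K$ be independent sums of $L+O(1)$ standardized steps, conditioned on a mean $\bar u$ with $K\bar u^2\le10a$. Then $u$ can be coupled with a standard Gaussian vector $y$ in $\{\sum y_i=0\}$ so that, with probability at least $1-n^{-2}$, all partial sums of
\[
\sqrt L\,(\Pi u-y)-\tfrac\kappa6F(\bar u+y)
\]
are at most $1/\sigma+Ca^{3/2}L^{-1/2}$ in absolute value.
\end{lemma}

\begin{proof}
Add to the $K-1$ interior partial sums independent triangular variables on $[-1/\sigma,1/\sigma]$. Their density is then the multilinear interpolation of the mass function. By Chernoff's bound and \eqref{saddle}, $|\Pi u|\le9\sqrt a$ except with probability $n^{-3}$.

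Put $\epsilon=\kappa/(6\sqrt L)$. Insert $I(x)=x^2/2-\kappa x^3/6+O(x^4)$ in \eqref{saddle}. Expand the quartic remainder about $\bar u$; its terms of order zero and one cancel. The interpolation has relative error $O(a/L)$. So, for $|\Pi u|\le11\sqrt a$, the log density of $\Pi u$ relative to Gaussian measure $\mathsf N$ is
\[
\epsilon\{u\cdot F(u)-\operatorname{div}F(u)\}+O\big((a/L)(1+|\Pi u|^2)\big).
\]

Write $\Pi u=y+\epsilon F(\bar u+y)$. On $|y|\le10\sqrt a$ this is a change of variables with $|F|\le C\sqrt a\,|y|$ and $\|\nabla F\|\le C\sqrt a$. It cancels the term of first order in $\epsilon$. Hence the law $\nu$ of $y$ satisfies
\[
|\log d\nu/d\mathsf N|\le e(1+|y|^2)\quad\text{on this ball},\qquad e=Ca/L .
\]
It suffices to couple $\nu$ and $\mathsf N$ within distance $r=Ce\sqrt a$.

For $A$ in the ball, H\"older's inequality gives $\nu(A)\le C^e\mathsf N(A)^{1-8e}$, and the same with $\nu$ and $\mathsf N$ interchanged. Since $(\log\Phi)'(z)\ge c(1+|z|)$ for $z\le1$, it follows for all Borel $A$ that
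\[
\nu(A)\le\Phi\big(\Phi^{-1}(\mathsf N(A))+r\big)+2n^{-3}\qquad\text{if }\mathsf N(A)\le\tfrac12,
\]
and again the same with the measures interchanged.

Let $A,A'$ be at distance at least $r$. The Gaussian isoperimetric inequality (Borell, 1975) states that $\Phi^{-1}(\mathsf N(A))+\Phi^{-1}(\mathsf N(A'))\le-r$. We claim that
\[
\nu(A)+\mathsf N(A')\le1+2n^{-3}.
\]
If $\mathsf N(A)\le\frac12$, this follows from the preceding display. If $\mathsf N(A)>\frac12$, we may assume $\nu(A)>\frac12$. Apply the interchanged inequality to $A^c$, and note that $p\mapsto\Phi(\Phi^{-1}(p)-r)$ is increasing and $1$-Lipschitz on $[0,\frac12]$. Strassen's theorem completes the proof.
\end{proof}

The next lemma combines Strassen's theorem with large deviations, a device also used by Yu (2019).

\begin{lemma}\label{l4}
Let $d$ be large. Let $\ell u_1,\dots,\ell u_d$ be the cell sums of a block, conditioned on a mean $\bar u=x(\bar z)$ with $d\ell\bar u^2\le10a$. Then $u$ can be coupled with a standard Gaussian vector $\sqrt\ell\,y$ in $\{\sum y_i=0\}$ so that, with probability at least $1-n^{-2}$, all partial sums of
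\begin{equation}\label{disc}
(\ell/a)\big\{\Pi u-y-\Pi v(\bar z+y)-\tfrac\kappa6\bar zy\big\}
\end{equation}
are at most $\eta$ in absolute value.
\end{lemma}

\begin{proof}
We argue along subsequences on which $\ell/a\to\tau'$ and $\bar z$ converges. Put $\Lambda=d\tau'$ and $\|y\|_2^2=\tau'\sum y_i^2$, so that $\bar z=O(\Lambda^{-1/2})$. By \eqref{saddle} and Chernoff's bound, $\Pi u$ and $y$ satisfy large deviation principles at speed $a$. Their rate functions are
\[
\tau'\sum_i\{I(u_i)-I(\bar u)\}\qquad\text{and}\qquad\tfrac12\|y\|_2^2 .
\]
Both are convex and vanish only at the origin. Call two vectors \emph{partners} if the partial sums in \eqref{disc} are strictly less than $\eta$. We first show that every vector of rate at most $3$, on either side, has a partner of no greater rate. Here $o(\cdot)$ refers to $d\to\infty$.

Let $\zeta=b+w$, where $b=O(\Lambda^{-1/2})$ is a scalar, $\bar w=0$ and $\|w\|_2\le5$. Suppose the $x(\zeta_i)$ have mean $\bar u$. Then
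\[
\Lambda(\bar z-b)=\tau'\sum_i\{v(b+w_i)-v(b)-v'(b)w_i\}+\Lambda\{v(b)-v(\bar z)\}.
\]
The last term is $O(\Lambda^{-1/2})$ times the left-hand side. The sum is $\tau'\sum v(w_i)+o(1)\|w\|_2^2$, because $v$ is continuous and is smooth near $0$. Hence, with $g(w)=\Pi((w_i\omega(w_i))_i)$,
\begin{equation}\label{costs}
\begin{split}
\|\zeta\|_2^2-\Lambda\bar z^2&=\|w\|_2^2-2\bar z\tau'\sum_iv(w_i)+o(\Lambda^{-1/2})\|w\|_2^2\\
&=\{1+o(\Lambda^{-1/2})\}\,\|w-\bar zg(w)\|_2^2 .
\end{split}
\end{equation}

Given $u$, choose $\zeta$ with $x(\zeta_i)=u_i$ and $\zeta_i^2/2=I(u_i)$. Set $y=\varrho\{w-\bar zg(w)\}$. Conversely, given $y$, set $w=\varrho\{y+\bar zg(y)\}$. Find $b=\bar z+O(1/\Lambda)$ by the intermediate value theorem, and put $u_i=x(b+w_i)$. In the second construction $\tau'\sum|v(w_i)-v(y_i)|=o(1)\|y\|_2^2$. By \eqref{costs}, a suitable $\varrho=1-o(\Lambda^{-1/2})$ ensures in both constructions that the rate does not increase.

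In both constructions $\Pi u-y=\Pi v(\zeta)+w-y$. By continuity of $\omega$,
\[
\tau'\sum|v(\zeta_i)-v(\bar z+y_i)|=o(1).
\]
By the Cauchy--Schwarz inequality and the bound $|\omega(z)-\kappa/6|\le C|z|$,
\[
\tau'\sum|w_i-y_i-\tfrac\kappa6\bar zy_i|=o(1).
\]
So the two vectors are partners. By convexity, a positive rate can be made to decrease strictly.

Now fix $d$ and suppose the lemma fails. By Strassen's theorem there are closed sets $A_n,A_n'$ whose probabilities add up to more than $1+n^{-2}$, and such that every pair in $A_n\times A_n'$ violates the bound. Pass to Kuratowski limits $A,A'$. No point of $A$ has a partner in $A'$. Each of the two sets has minimal rate at most $2$. They cannot both contain the origin.

Suppose the minimal rate on $A$ is $r>0$; the other case is symmetric. A minimizer has a partner of rate less than $r$. A neighbourhood of this partner eventually misses $A_n'$. So $1-\P(A_n')\ge n^{-r+c}$, while $\P(A_n)\le n^{-r+o(1)}$. This is a contradiction.
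\end{proof}

\subsection{Construction of the Gaussian flow}\label{s34}

\begin{lemma}\label{l5}
If $d$ is large, there is a field $U$ satisfying \eqref{U1}--\eqref{U3}.
\end{lemma}

We need a field with nearly the divergence of $G$ and a smaller supremum. We build it from two quadratic fields. One has a small maximum on typical stretches, and the other has nearly optimal tails.

For a grid point $t$ and cells $y,z$, let $r$ be the diameter of $\{t,y-\frac12,z-\frac12\}$. Lemma \ref{l6} provides symmetric matrices $q_t^M(y,z)$ for each integer $M\ge1$. They are translation invariant and odd under reflection about $t$. They satisfy $|q^M_t|\le C/r$ and $|q^M_t-q^M_{t-1}|\le C/r^2$. Writing $|q|$ for the matrix of absolute values, they also have the following properties.
\begin{itemize}
\item[(Q1)] The symmetrization of $(q^M_x-q^M_{x-1})(y,z)$ in $(x,y,z)$ is $\frac16\mathbf 1\{x=y=z\}$.
\item[(Q2)] $|q_t^1|$ has norm at most $\frac19$, and $\sum_{r_1\le r\le r_2}q_t^1(y,z)^2\le\frac1{108}\log(r_2/r_1)+C_0$.
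\item[(Q3)] As $M\to\infty$, $|q_t^M|$ has norm at most $\frac1{12}+o(1)$. For fixed $t-y$, the entry $q_t^M(y,y)$ tends to $\frac1{12}$ if $y\le t$ and to $-\frac1{12}$ if $y>t$.
\item[(Q4)] Restricted to cells at distance at least $w\ge3$ from $t$, the matrix $|q^M_t-q^M_{t-1}|$ has norm at most $C_0/w$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{l5}]
After $d$ we choose $M$ large and then $\eps$ small. Constants multiplying $\eps$ do not depend on $\eps$. Constants multiplying negative powers of $d$ do not depend on $d$.

Extend $Z$ to all integers by independent standard Gaussians. Call a field $V$ \emph{null} if
\[
\E\big|\E(\D V\mid Z_1,\dots,Z_N)\big|\le n^{-c}.
\]
Write $V\equiv\hat V$ if $V-\hat V$ is a null field plus a field of norm $\preceq o(a)$. It suffices to find a null $U$ satisfying the remaining bounds. Those bounds are convex, so they survive conditional expectation given $Z_1,\dots,Z_N$. All functions below are smooth, with derivatives of polynomial growth.

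The operators $\D_i$ commute. So the following finitely supported fields have $\sum_{i\in\mathbb Z}\D_iV_i'=0$, and are null:
\begin{gather}
V(t)=\sum_z\D_z\{A(t,z)-A(t,z-1)\},\qquad A\text{ antisymmetric},\label{null1}\\
V'=e'\sum_i\D_iw_i-(e'\cdot Z)w+\partial_{e'}w,\qquad e\text{ deterministic}.\label{null2}
\end{gather}
We use \eqref{null2} as follows. Let $E$ be a finite-dimensional space of directions. Let $\mathsf P_u$ be the Ornstein--Uhlenbeck semigroup in those directions, and let $\E_E$ integrate them out. For a function $f$ put
\begin{equation}\label{OU}
w=\int_0^\infty\nabla_E\mathsf P_uf\,du=\int_0^\infty e^{-u}\mathsf P_u\nabla_Ef\,du .
\end{equation}
Then $\sum_i\D_iw_i=f-\E_Ef$. Mehler's formula gives $|\nabla_E\mathsf P_uf|\le(e^{2u}-1)^{-1/2}(\mathsf P_uf^2)^{1/2}$, so $\big\||w|\big\|_p\le2\|f\|_p$ for $p\ge2$.

\emph{Step 1: stages.} Put $\Theta=\lceil e^{\sqrt a}\rceil$ and $L_j=\lceil n^\eps\rceil^j$. Let $J$ be the least index with $L_J\ge n^{1/2+\eps}$. Define cutoffs $\Gamma_j(r)$ by letting $\Gamma_1+\dots+\Gamma_j$ equal $1$ for $r\le L_j$, equal $0$ for $r\ge\Theta L_j$, and be linear in $\log r$ between. For $2\le j\le J$ put
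\[
P_j(t)=Q(\kappa\Gamma_jq_t^1),\qquad T_j(t)=Q(\kappa\Gamma_jq_t^M).
\]
Also put $T_1=Q(\kappa\Gamma_1q^M_t)+H^{h-\psi}$ and $P_1=T_{J+1}=0$. By \eqref{quad}, in $L^p$ with $p=a$, these fields are $O(a)$ and their gradients are $O(\sqrt a)$. Their increments, and the gradients of their increments, are $O(a/L_{j-1})$.

By reflection, $\Gamma_jq^1_t$ has a symmetric spectrum. For $|\lambda|\le\frac19$, convexity gives $-\log(1-64\lambda^2)\le81\lambda^2\log\frac{81}{17}$. So \eqref{quad} and (Q2) give
\[
\log\E e^{\pm4Q(\Gamma_jq_t^1)}\le\tfrac{81}{4\cdot108}\log\tfrac{81}{17}\,(\eps+o(1))a\le0.293\,\eps a .
\]
Since $|\kappa|\le6\gamma_\psi$ and $4\times0.329-0.293>1.02$, we obtain
\begin{equation}\label{typ}
\P(|P_j(t)|>1.974\,\gamma_\psi\eps a)\le n^{-1.02\eps}.
\end{equation}
What matters here is that $1.974<2$ and $1.02>1$.

Fix a window of bounded size around $t$. By (Q3), the unit vectors of its cells are approximate eigenvectors of $\Gamma_1q_t^M$ and of $(\Gamma_1+\Gamma_2)q_t^M$. Up to a matrix of norm $o(1)$ as $M\to\infty$, each of these is therefore diagonal on the window, with entries $\pm\frac1{12}$, and does not couple the window to its complement. Take the window to have half-width $d^2$.

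A cell $i$ of the window contributes $\pm\frac12\{\kappa Z_i^2/6+b_i(h-\psi)_\ell(Z_i)\}$ to $T_1(t)$, with $b_i\in[0,1]$. By \eqref{v0} this is at most $\frac12(\gamma_\psi+\eta)Z_i^2$ in absolute value. So each of $\pm T_j(t)$ and $\pm(T_j+T_{j+1})(t)$ is at most $Q(A)+C$, for some $A$ with $\|A\|\le\gamma_\psi/2+\eta$ and $\|A\|_{\HS}^2\le C\eps a$. With $\gamma'=\gamma_\psi+3\eta$, this gives
\begin{equation}\label{tight}
\E e^{|T_j(t)|/\gamma'}+\E e^{|T_j(t)+T_{j+1}(t)|/\gamma'}\le n^{C\eps}.
\end{equation}
The same description of the window, together with (Q4), gives
\begin{equation}\label{raw}
\max_{1\le i\le N}\big|(T_1+H^\psi)_i'-\kappa Z_i^2/6-h_\ell(Z_i)\big|\preceq Ca/d .
\end{equation}

\emph{Step 2: replacing $G$.} We compare \eqref{divG} with (Q1). The divergence of $G_1-\sum_jQ(\kappa\Gamma_jq^M_t)$, conditioned on $Z_1,\dots,Z_N$, comes only from the last term of \eqref{divG} and from entries with $r\ge L_J-1$. Its second moment is $O(1/N+N/L_J^2)$. So this field is null.

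Next, $H^h-G_2=\sum_ih_\ell(Z_i)e_i$. Here $e_i$ is deterministic, is supported on the triple $\cT$ centred at the block of $i$, and has increments at most $1/d$. Apply \eqref{null2} and \eqref{OU} with $f=h_\ell(Z_i)$, with $e=e_i$, and with $E$ the vectors on $\cT$ of sum zero. Because $h$ vanishes near $0$,
\[
|h_\ell(z)|\le Cz^4/a,\qquad|h_\ell'(z)|\le Cz^2/\sqrt a,\qquad|h_\ell''|\le C .
\]
Sum over the cells $i$ of one block. The terms $e'\E_Ef$, $(e'\cdot Z)w$ and $\partial_{e'}w$ have $\ell^1$ norms at most
\[
C(|Z_\cT|^4/d+d)/a,\qquad C|Z_\cT|(|Z_\cT|^2+d)/\sqrt{ad},\qquad C .
\]
Consequently
\begin{equation}\label{step2}
G-H^\psi\equiv\sum_jT_j+\mathcal Q ,
\end{equation}
where $\|\mathcal Q\|$, and the largest total variation of $\mathcal Q$ on a block, are $\preceq Ca/\sqrt d$.

\emph{Step 3: using $P_j$ at typical places.} Let $\phi_{j,b}$ be the hat functions centred at the points $b\Theta^3L_j$, which form a partition of unity. We use only those whose supports meet $[-N,2N]$. Put
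\[
\mathcal M_{j,b}=a^{-1}\log\sum_{t\in\operatorname{supp}\phi_{j,b}}\sum_\pm\big\{e^{\pm aP_j(t)}+e^{\pm aT_j(t)/C_1}\big\}.
\]
This exceeds the maximum of $|P_j|$ and $|T_j|/C_1$ over the support by at most a constant. Let $\chi_{j,b}\in[0,1]$ be a fixed smooth function of $\mathcal M_{j,b}/(\gamma_\psi\eps a)$ that equals $0$ below $1.98$ and $1$ above $2$. Its gradient is $O(a^{-1/2})$ in $L^p$.

By the increment bounds, the maximum is determined up to $O(1)$ by $n^{\eps+o(1)}$ points. So \eqref{typ} and \eqref{tight} give, for large $C_1$,
\begin{equation}\label{rare}
\P(\chi_{j,b}>0)\le n^{-c}.
\end{equation}
Put $\chi_j=\sum_b\chi_{j,b}\phi_{j,b}$. Then
\begin{equation}\label{quiet}
\chi_j(t)<1\quad\text{implies}\quad|P_j(t)|\le2\gamma_\psi\eps a\ \text{ and }\ |T_j(t)|\le C\eps a .
\end{equation}
Let $V_1=T_1$, and let $V_j=\chi_jT_j+(1-\chi_j)P_j$ for $j\ge2$. We claim that $V_j\equiv T_j$.

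Let $u(x;y,z)$ be the increment of $\kappa(q_t^M-q_t^1)(y,z)$ at $t=x$. Its cyclic sum vanishes by (Q1), and $\sum_xu(x;y,z)=0$. Hence $\sum_xu(z;x,y)$ is odd in $y-z$. By reflection it is also even, so it vanishes. Put
\[
p_t(y,z)=\tfrac23\sum_{x\le t}\{u(x;y,z)-u(z;x,y)\},\qquad
\alpha(t,s;y)=\sum_{t<z\le s}p_t(y,z),
\]
where the last sum is read with a minus sign if $s<t$. The symmetric part of $p_t$ is $\kappa(q_t^M-q_t^1)$.

The full sum over $x$ vanishes. We may therefore sum over the side of $t$ opposite to the farther of $y$ and $z$, which gives $|p_t|\le C/r$. The summand defining $p_t$ is antisymmetric in $(x,z)$, so $\alpha$ is antisymmetric in $(t,s)$. Thus $|\alpha|$ is at most both $C|t-s|/(1+|y-t|)$ and $C|t-s|/(1+|y-s|)$. In particular, $\alpha$ is bounded.

Apply \eqref{null1} to
\[
A(t,s)=\sum_b(1-\chi_{j,b})\sum_y\phi_{j,b}(y)\,\alpha(t,s;y)\,\Gamma_j\big(\operatorname{diam}\{t,s,y-\tfrac12\}\big)Z_y .
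\]
The resulting null field is
\[
\sum_b\big\{(1-\chi_{j,b})Q(K_{t,b})+Z^\top K_{t,b}\nabla\chi_{j,b}\big\},
\]
with a bounded number of nonzero terms at each $t$. The matrix $K_{t,b}$ differs from $\phi_{j,b}(t)\Gamma_jp_t$ by entries of size at most
\[
C\{1/(r\sqrt a)+1/(\Theta^3L_j)\}\,\mathbf 1\{r\le2\Theta L_j\}.
\]
By the Schur test, this difference has norm $O(a^{-1/2})$. Its Hilbert--Schmidt norm is $O(1)$. So it contributes $O(\sqrt a)$ in $L^p$. Also $|K_{t,b}^\top Z|=O(\sqrt a)$, so the gradient term is $O(1)$. The null field is therefore $(1-\chi_j)(T_j-P_j)+o(a)$, which proves the claim.

\emph{Step 4: truncation.} Put
\[
u_j=\gamma'\{1-2(j-1)\eps+C_2\eps\}a .
\]
Let $\xi_j(t)\in[0,1]$ be a function of $T_j(t)$ and $(T_j+T_{j+1})(t)$ with bounded derivatives. We require it to equal $1$ when both are at most $u_j$ in absolute value, and $0$ when either exceeds $u_j+1$. For large $C_2$, \eqref{tight} gives
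\[
\P(\xi_j(t)<1)\le n^{-1-2\eps}L_{j-1}^2 .
\]
The increments of $V=(1-\xi_j)V_j$, and their gradients, are $O(a^C/L_{j-1})$ in $L^p$. They vanish unless $\xi_j<1$ at an end of the cell. By the standard bound for the Gaussian divergence and H\"older's inequality,
\[
\E(\D V)^2\le\sum_{i=1}^N\E\big(V_i'^2+|\nabla V_i'|^2\big)\le n^{-\eps}.
\]
So $\bar V_j:=\xi_jV_j\equiv V_j$.

\emph{Step 5: removing coarse stages at rare places.} Put
\[
W=\sum_j\bar V_j\prod_{i\le j-2}(1-\chi_i),\qquad O_i=\sum_{j\ge i+2}\bar V_j\prod_{i<i'\le j-2}(1-\chi_{i'}).
\]
Then $\sum_j\bar V_j-W=\sum_i\chi_iO_i$. We claim that $\chi_iO_i\equiv0$.

The increments of $O_i$ are $O(a^C/L_{i+1})$. So, up to $o(1)$,
\[
\chi_iO_i=\sum_bf_b\,\phi_{i,b},\qquad f_b=\chi_{i,b}\,O_i(b\Theta^3L_i).
\]
Both $f_b$ and its gradient are $O(a^C)$ in $L^p$.

Double the support of $\phi_{i,b}$ about its centre, and divide it into pieces of $\Theta^2L_i$ cells. Let $E$ be the vectors on this interval that have sum zero on each piece. Apply \eqref{null2} and \eqref{OU} with $f=f_b$ and $e=\phi_{i,b}$. Since $e'\perp E$, the derivative $\partial_{e'}$ commutes with \eqref{OU}. Partial sums of a vector in $E$ are at most $(\Theta^2L_i)^{1/2}$ times its norm, while $|e'|^2=2/(\Theta^3L_i)$. So the last two terms of \eqref{null2} contribute $O(a^C\Theta^{-1/2})$.

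It remains to bound $\E_Ef_b$. Resample the sums over the pieces. The matrices of stage $i$ are supported on $O(\Theta L_i)$ cells, a fraction $O(1/\Theta)$ of a piece. So the fields of stage $i$, and with them $\chi_{i,b}$, change by $O(a^C\Theta^{-1/2})$ in $L^p$. By \eqref{rare},
\[
\|\E_E\chi_{i,b}\|_p\le n^{-c}+a^C\Theta^{-1/2}.
\]
The Cauchy--Schwarz inequality now gives $\|\E_Ef_b\|_p=o(1)$. The doubled supports have bounded overlap, so the claim follows.

\emph{Step 6: conclusion.} Steps 2--5 give a null field $U$ with
\[
G-H^\psi-U=W+\mathcal Q+o(a).
\]
Fix $t$. Put $\pi_k=\chi_k\prod_{i<k}(1-\chi_i)$ for $k<J$, and $\pi_J=\prod_{i<J}(1-\chi_i)$. These weights add up to $1$, and
\[
W=\sum_k\pi_k\sum_{j\le k+1}\bar V_j,\qquad\sum_k\pi_k\sum_{j<k}\chi_j\le1 .
\]
If $\pi_k>0$, then \eqref{quiet} applies to every $j<k$. Hence
\[
\sum_{j<k}|\bar V_j|\le2\gamma_\psi(k-1)\eps a+C\eps a\Big(1+\sum_{j<k}\chi_j\Big).
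\]
By \eqref{quiet} again, $|V_j-T_j|\le C\eps a$ always. The definition of $\xi_k$ and $\xi_{k+1}$ then gives
\[
|\bar V_k+\bar V_{k+1}|\le|\xi_kT_k+\xi_{k+1}T_{k+1}|+C\eps a\le u_k+1+C\eps a .
\]
The growth of the first bound in $k$ is offset by the decrease of $u_k$. Thus $|W|\le(\gamma'+C\eps)a$, which proves \eqref{U1}.

With probability $1-n^{-\eps}$ we have $\xi_1=1$ on $[0,N]$. On that event $W'=T_1'+o(1)$. On each block, $G'$ differs from $\kappa Z_i^2/6+h_\ell(Z_i)$ by a vector of norm $\preceq Ca/\sqrt d$. Together with \eqref{raw} and the bound on $\mathcal Q$, this proves \eqref{U2}.

Finally, the same representation of $W$ gives
\[
|W(t)|\le\sum_j|P_j(t)|+2\max_j|T_j(t)|+C\eps a .
\]
For each choice of signs, $\sum_j\pm P_j(t)$ is a form of norm at most $|\kappa|/9$ and squared Hilbert--Schmidt norm at most $C_0a$. Also $|H^\psi(t)|$ is at most $\gamma$ times the cost of one triple. So \eqref{quad} and \eqref{tight} give \eqref{U3}.
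\end{proof}

\begin{lemma}\label{l6}
There are matrices $q^M_t$ with the properties listed before the proof of Lemma \ref{l5}.
\end{lemma}

\begin{proof}
Let $c_M=(M+1)/24$. For real $y<z$ define
\[
k(t;y,z)=c_M\times\begin{cases}
-(y-t)^M/(z-t)^{M+1},&t\le y,\\[2pt]
\{(z-t)^M(t-y)-(t-y)^M(z-t)\}/(z-y)^{M+2},&y\le t\le z,\\[2pt]
(t-z)^M/(t-y)^{M+1},&z\le t .
\end{cases}
\]
Extend $k$ symmetrically in $y$ and $z$. Let $q^M_t(y,z)$ be its integral over the unit cells $y$ and $z$. The kernel is continuous in $t$ and homogeneous of degree $-1$. The symmetries and the decay bounds are immediate.

Let $x<y<z$, and put $A=y-x$, $B=z-y$ and $c'=c_M(A+B)^{-M-2}$. Then
\begin{align*}
\partial_tk(x;y,z)&=c'(MA^{M-1}B-A^M),\\
\partial_tk(z;x,y)&=c'(MB^{M-1}A-B^M),
\end{align*}
and $\partial_tk(y;x,z)$ is minus their sum.

For a step function $f$ with compact support, let $V^\epsilon(t)$ be the integral of $k(t;y,z)f(y)f(z)$ over $\operatorname{diam}\{t,y,z\}>\epsilon$. By the cancellation just noted, only the jumps at the cutoff contribute to $\int f\,dV^\epsilon$. Hence
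\[
\int f\,dV^\epsilon=2c_M\int\!\!\int_0^\epsilon\frac{A^M+(\epsilon-A)^M}{\epsilon^{M+1}}f(x)f(x+A)f(x+\epsilon)\,dA\,dx .
\]
As $\epsilon\to0$, the right-hand side tends to $\frac16\int f^3$, and $V^\epsilon$ converges uniformly. This proves (Q1).

By the Schur test, a kernel $g$ on $(0,\infty)^2$ that is homogeneous of degree $-1$ has norm at most $\int_0^\infty|g(1,x)|x^{-1/2}dx$. For $y,z$ on the same side of $t$, this bound is
\[
\frac{2c_M}{M+1/2}=\frac{M+1}{6(2M+1)}.
\]
For $y,z$ on opposite sides it is
\[
c_M\int_0^\infty|x^M-x|(1+x)^{-M-2}x^{-1/2}dx ,
\]
which vanishes for $M=1$ and is $O(M^{-1/2})$ in general. Integration over cells does not increase norms. This gives the norm bounds in (Q2) and (Q3).

For $M=1$, the integral of $k^2$ over diameters in $[r_1,r_2]$ is
\[
\frac4{144}\int_{r_1}^{r_2}\!\!\int_0^z\frac{y^2}{z^4}\,dy\,dz=\frac1{108}\log\frac{r_2}{r_1},
\]
which completes (Q2). The diagonal entry for the $i$th cell from $t$ has absolute value
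\[
\frac1{12}\int_{i-1}^i\Big\{1-\Big(\frac{i-1}z\Big)^{M+1}\Big\}dz ,
\]
which completes (Q3).

For (Q4), apply the Schur test to $\min(|y-t|,|z-t|)\,|\partial_tk|$. The same-side and opposite-side integrals are at most
\begin{gather*}
2c_M\int_0^1x^{M-1/2}\{M(1-x)+x\}\,dx,\\
2c_M\int_0^\infty(Mx+1)x^{1/2}(1+x)^{-M-2}dx .
\end{gather*}
Both are bounded uniformly in $M$.
\end{proof}

\section{Discussion}

The two scan statistics play different parts in the result. The fixed-window statistic \eqref{scan1} determines the leading term: by Remark \ref{r2} and Proposition \ref{p1} with $\psi=0$, the optimal error is $(\sigma\gamma+o(1))\log n$ whether or not (E) holds. Under (E), the CUSUM statistic \eqref{scan2}, with a correction for the lattice, determines the error exactly.

Condition (E) enters through \eqref{cheap}. The walk pattern that best fits an extreme Gaussian drop is far more common than the drop itself, so it can be planted without visibly changing the law of the walk. When (E) fails, the two patterns may be equally rare. We do not know the second-order term in that situation.

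The exponent $c$ produced by the proof is very small, and the coupling is not explicit. So the results identify the best possible asymptotic error but do not replace finite-sample inequalities such as that of Bretagnolle and Massart. They concern the error in probability. Step 4 of Lemma \ref{l5} discards events on which the error may be large, and we make no claim about the smallest expected error. Finally, Theorem \ref{t1} treats one sample size at a time. The corresponding questions for the sequential empirical process and for samples in higher dimensions are not addressed here.

\end{document}
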